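\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Real}{Re}
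\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Div}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Topology of high-energy eigenfunctions]{Eigenfunctions of analytic and of generic metrics whose topological complexity grows arbitrarily fast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$ and let $F$ be any increasing function. We construct a real-analytic metric on $\SS^n$, as close as desired to the round one, such that for infinitely many eigenvalues $\la$ some eigenfunction has a smooth nodal set whose Betti numbers $b_1,\dots,b_{n-2}$ are all at least $F(\la)$. The same lower bound holds for the number of nondegenerate critical points of an eigenfunction, and of nondegenerate common zeros of $n$ eigenfunctions. Thus the theorems of Milnor--Thom and B\'ezout have no analog on analytic manifolds. We also show that, for $n\geq2$, arbitrarily fast growth of the number of critical points is generic among the smooth metrics close to the flat metric of $\TT^n$.
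\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n$, and consider the real solutions of
\[
\De u=-\la u\,.
\]
A guiding principle in the study of these functions is that they resemble polynomials of degree $\sqrt\la$. On the round sphere $\SS^n$ and on the flat torus $\TT^n=(\RR/2\pi\ZZ)^n$ this is literally true. There the theorems of Milnor--Thom~\cite{Mi} and B\'ezout show that the following quantities are $O(\la^{n/2})$: the Betti numbers of the nodal set $u^{-1}(0)$, the number of nondegenerate critical points of $u$, and the number of nondegenerate common zeros of $n$ eigenfunctions. Whether the eigenvalue controls these quantities on other manifolds is a classical problem; see Yau's questions on nodal and critical sets~\cite{Ya82,Ya93} and Arnold's Problem 2003-10~\cite{Ar}. Bounds of this order are known on average for random sums of eigenfunctions~\cite{GW}, and for coarse counts that ignore small oscillations~\cite{PS,BP}.

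For smooth metrics the answer is negative. Buhovsky, Logunov and Sodin~\cite{BLS} found a Liouville metric on $\TT^2$ with a sequence of eigenfunctions that have infinitely many isolated critical points, and related examples appear in~\cite{BCH,BP}. Such examples cannot be analytic, and they cannot be generic either, since the eigenfunctions of a generic metric are Morse~\cite{Uh}. In both of these classes the counts are finite, and the problem is to determine how fast they can grow. To our knowledge, not even the bound $O(\la^{n/2})$ had been ruled out in either class.

The analytic case is of particular interest because this is where the polynomial principle has been most successful. Donnelly and Fefferman~\cite{DF} proved that for analytic metrics the nodal volume is of order $\sqrt\la$, while counterexamples to the upper bound for smooth metrics have recently been announced~\cite{OA}. Betti numbers of level sets of local solutions were studied by Lin and Liu~\cite{LL}, and Koirala~\cite{Ko} has constructed harmonic functions whose nodal sets have unbounded topology. Local solutions, however, form an infinite-dimensional space, and such examples do not yield eigenfunctions of a fixed metric.

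Our main theorem shows that analytic metrics obey no growth bound at all. Throughout the paper, $F:[0,\infty)\to[1,\infty)$ is an arbitrary increasing function, which we may take to be continuous, and $b_p$ is the $p$-th Betti number with real coefficients.

\begin{theorem}\label{T.main}
Let $n\geq3$. Every $C^\infty$ neighborhood of the round metric of $\SS^n$ contains a real-analytic metric with infinitely many eigenvalues $\la$ whose eigenspace contains:
\begin{enumerate}
\item a function $u$, with $0$ as a regular value, such that
\[
b_p\big(u^{-1}(0)\big)\geq F(\la)\qquad\text{for all }1\leq p\leq n-2\,;
\]
\item a function $U$ with at least $F(\la)$ nondegenerate local maxima, lying in different connected components of $\{U>1\}$;
\item $n$ functions with at least $F(\la)$ nondegenerate common zeros.
\end{enumerate}
\end{theorem}

The ranges of $n$ and $p$ in the first item are optimal. Indeed, a regular nodal set in $\SS^n$ with $m$ components determines $m+1$ nodal domains, so $b_0=b_{n-1}=O(\la^{n/2})$ by Courant's theorem and Weyl's law.

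Our second theorem shows that genericity does not restore a bound for critical points, even on surfaces.

\begin{theorem}\label{T.generic}
Let $n\geq2$. The flat metric of $\TT^n$ has an open neighborhood $\cN$ in the space of smooth metrics, independent of $F$, with the following property. Every metric in a residual subset of $\cN$ has infinitely many simple eigenvalues $\la$ with an eigenfunction that has at least $F(\la)$ nondegenerate local maxima.
\end{theorem}

The strategy comes from the work of Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} on nodal sets in the round sphere and the flat torus. They use the high multiplicity of the eigenvalues to reproduce a prescribed local model by an eigenfunction, which they call inverse localization, and they transfer the topology of the model by structural stability. In their argument the model is chosen first and the eigenvalue last. We need the opposite order, and for this an approximate reproduction is not enough.

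We therefore make inverse localization exact, absorbing the error in the metric. On the sphere we use a family of analytic metrics that all share a large space of spherical harmonics. Each of them also has eigenfunctions that do depend on the metric. After an arbitrarily small analytic perturbation, one of the latter is reproduced exactly along a subsphere of codimension two by a spherical harmonic with the same eigenvalue. The difference then vanishes to second order on the subsphere. With the eigenvalue now fixed, a much smaller perturbation unfolds this degeneracy into as much structurally stable topology as we wish, and the process can be repeated.

Deducing fast growth from the density of infinitely degenerate objects is an idea used by Kaloshin~\cite{Ka} and Asaoka~\cite{As} for periodic points, and our use of a KAM torus in Theorem~\ref{T.generic} follows~\cite{As}. It is also akin to the counterexamples to the transcendental B\'ezout problem~\cite{CS,GKP}. The device of computing the metric from the desired eigenfunction appears in~\cite{BCH}.

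Since constants are eigenfunctions, the second item of Theorem~\ref{T.main} shows that no version of Courant's theorem holds for linear combinations:

\begin{corollary}
For $n\geq3$ there is an analytic metric on $\SS^n$ such that, for arbitrarily large $\la$, a sum of two eigenfunctions with eigenvalues at most $\la$ has at least $F(\la)$ nodal domains.
\end{corollary}

Sections~\ref{S.sphere} and~\ref{S.torus} contain the exact inverse localization theorems on $\SS^n$ and $\TT^n$. Theorems~\ref{T.main} and~\ref{T.generic} are deduced from them in Sections~\ref{S.main} and~\ref{S.generic}. In Section~\ref{S.final} we indicate the cases that our results leave open.

\section{An exact inverse localization theorem on the sphere}\label{S.sphere}

Let $n\geq3$. We write the points of $\SS^n\subset\CC\times\CC\times\RR^{n-3}$ as $(z,w,y)$, with $z=x_1+ix_2$ and $w=x_3+ix_4$, and we set
\[
t:=|z|^2\,,\qquad X:=x_1\partial_{x_2}-x_2\partial_{x_1}\,,\qquad \Theta:=x_3\partial_{x_4}-x_4\partial_{x_3}\,,\qquad \la_l:=l(l+n-1)\,.
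\]
The subscript $0$ refers to the round metric. Let $\cA$ be the real Banach algebra of continuous functions on the disk $D:=\{t\in\CC:|t|\leq2\}$ that are holomorphic in its interior and real on the real axis, with the supremum norm $\|\cdot\|$. We fix $0<\ka\leq1$ and consider the ball
\[
\cB:=\{V\in\cA:\|V-\ka\|<\ka/20\}\,.
\]

For $V\in\cB$ put $a:=V/(1+\sqrt{1+tV})$. This function is analytic near $[0,1]$ and satisfies $2a+ta^2=V$. We define an analytic metric $g_V$ by giving the length of covectors,
\[
|\xi|_{g_V}:=\big|\xi+a(t)\,\xi(\Theta)\,X^\flat\big|_0\,,
\]
where $X^\flat:=g_0(X,\cdot)$. Shears of this kind are familiar from the construction of isospectral metrics~\cite{Sc}. Notice that $g_V\to g_0$ in $C^\infty$ as $\ka\to0$, uniformly in $V\in\cB$. Since $X^\flat(\Theta)=0$, the shear has determinant one, so $g_V$ and $g_0$ have the same volume form. As $|X|_0^2=t$, the Laplacian of $g_V$ is
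\begin{equation}\label{Lap}
\De_V=\De_0+2a\,X\Theta+ta^2\,\Theta^2\,.
\end{equation}

We shall use two kinds of eigenfunctions. The first is the space $\cY_l$ of real spherical harmonics of degree $l$ with $\Theta Y=0$. By~\eqref{Lap}, they are eigenfunctions with eigenvalue $\la_l$ for every $V$. Suppose that $l$ is even, and let $P$ be a polynomial in $x_1^2,|w|^2,y_1^2,\dots,y_{n-3}^2$ whose degree in the Cartesian coordinates is at most $l$. Multiplying its homogeneous parts by powers of $x_1^2+|w|^2+|y|^2$, we get a homogeneous polynomial $\widetilde P$ of degree $l$. Then
\begin{equation}\label{ext}
\cH P:=\sum_{j\geq0}\frac{(-1)^jx_2^{2j}}{(2j)!}\,\De_{\RR^{n+1}}^j\widetilde P
\end{equation}
belongs to $\cY_l$, is even in $x_2$ and in each $y_i$, and equals $P$ on $\SS^n\cap\{x_2=0\}$. This freedom is the form in which we exploit the high multiplicity.

The second kind consists of the complex-valued functions $\psi=(zw)^NQ(t)$. On the round sphere one has
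\begin{gather*}
|\nabla t|^2=4t(1-t)\,,\qquad \De_0t=4-2(n+1)t\,,\\
\nabla z\cdot\nabla t=2(1-t)z\,,\qquad \nabla w\cdot\nabla t=-2tw\,.
\end{gather*}
Moreover, $(zw)^N$ is a spherical harmonic of degree $2N$, and $\De_V\psi=\De_0\psi-N^2V\psi$. Hence $\De_V\psi=-\la\psi$ if and only if
\begin{equation}\label{ODE}
L_NQ+(\la-\la_{2N}-N^2V)\,Q=0\,,
\end{equation}
where
\[
L_NQ:=4t(1-t)Q''+\big[4N(1-2t)+4-2(n+1)t\big]Q'\,.
\]
We can read this as an equation for $V$. Given $N$, $l$ and a real polynomial $Q$ without zeros in $D$, Equation~\eqref{ODE} holds with $\la=\la_l$ when $V$ is
\begin{equation}\label{VQ}
V[Q]:=\frac1{N^2}\Big(\la_l-\la_{2N}+\frac{L_NQ}Q\Big)\,.
\end{equation}
For even positive integers $N$ and $l$, we say that a real polynomial $Q$ is \emph{admissible} if it has no zeros in $D$ and
\[
Q(0)=1\,,\qquad 2N+2\deg Q\leq l\,,\qquad V[Q]\in\cB\,.
\]
In this case
\[
\Real\big((zw)^N\big)\,Q(t)\qquad\text{and}\qquad Y_Q:=\cH\big(x_1^N|w|^NQ(x_1^2)\big)
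\]
are eigenfunctions of $g_{V[Q]}$ with the same eigenvalue $\la_l$, and they coincide on the subsphere $\{x_2=x_4=0\}$.

The inverse localization theorem asserts that this coincidence occurs for a dense set of metrics. We will need it with parameters. To state it, for $E\in\RR$ and $\si\in\cA$ we set
\[
\cV(E,\si):=E+4(1-2t)\si+4t(1-t)\si^2\,.
\]

\begin{theorem}\label{T.sphere}
Let $|E-\ka|\leq\ka/10$ and $\ep>0$. Let $\cK\subset\cA$ be a compact set such that $\|\si\|\leq\ka/80$ and $\cV(E,\si)\in\cB$ for all $\si\in\cK$. For any large enough even $N$ there are an even $l$ and admissible polynomials $Q_\si$, depending continuously on $\si\in\cK$, such that
\[
\big\|V[Q_\si]-\cV(E,\si)\big\|<\ep\,.
\]
\end{theorem}

We first check that this theorem covers every metric of the family.

\begin{proposition}\label{P.inv}
Any $V\in\cB$ can be written as $\cV(E,\si)$ with $|E-\ka|\leq\ka/10$ and $\|\si\|\leq\ka/100$.
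\end{proposition}

\begin{proof}
By the maximum principle, the operator $Rf:=(f-f(\frac12))/(4(1-2t))$ has norm at most $1/6$ on $\cA$. Let $f_\si:=V-\ka-4t(1-t)\si^2$. Since $\|4t(1-t)\|\leq24$, on the ball $\|\si\|\leq\ka/100$ we have $\|f_\si\|\leq0.06\,\ka$, and the map $\si\mapsto Rf_\si$ has Lipschitz constant at most $0.08$. It is therefore a contraction of this ball. Its fixed point satisfies $V=\cV(E,\si)$ with $E:=\ka+f_\si(\frac12)$.
\end{proof}

The polynomials are obtained by discretizing an integral representation, as is customary in weighted polynomial approximation~\cite{ST}.

\begin{proposition}\label{P.poly}
Let $\cK$ be as in Theorem~\ref{T.sphere} and let $\ep'>0$. For large $N$ there are real polynomials $Q_\si$ of degree $d:=\lfloor\ka N/12\rfloor$, continuous in $\si\in\cK$, without zeros in $D$ and with $Q_\si(0)=1$, such that $\si_N:=Q_\si'/(NQ_\si)$ satisfies
\[
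\|\si_N-\si\|<\ep'\,,\qquad \|\si_N'\|\leq C\,.
\]
The constant $C$ does not depend on $N$ or $\si$.
\end{proposition}

\begin{proof}
By equicontinuity we can fix $r\in(\frac9{10},1)$ such that $\|\si(r\,\cdot)-\si\|<\ep'/2$ on $\cK$. Write $\zeta(\alpha):=\frac2re^{i\alpha}$ and
\[
h(\alpha):=\frac dN-2\Real\big[\zeta\,\si(r\zeta)\big]\,.
\]
This function is continuous and even, it has mean $d/N$, and $h\geq\ka/13-\ka/18>0$ for large $N$. Expanding $(t-\zeta)^{-1}=-\sum_{j\geq0}t^j\zeta^{-j-1}$, one finds that
\begin{equation}\label{Herg}
\si(rt)=\frac1{2\pi}\int_{-\pi}^\pi\frac{h(\alpha)}{t-\zeta(\alpha)}\,d\alpha\,,\qquad t\in D\,.
\end{equation}
Divide $[-\pi,\pi]$ into $d$ consecutive intervals of mass $1/N$ for the measure $h\,d\alpha/2\pi$. Their lengths are $O(1/N)$. Their medians $\alpha_j$ depend continuously on $\si$ and form a set that is symmetric about $0$. Hence
\[
Q_\si(t):=\prod_{j=1}^d\Big(1-\frac t{\zeta(\alpha_j)}\Big)
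\]
is real, and $\si_N=\frac1N\sum_j(t-\zeta(\alpha_j))^{-1}$ is a Riemann sum for~\eqref{Herg}. Since $|t-\zeta|\geq\frac2r-2$ on $D$, it follows that $\|\si_N-\si(r\,\cdot)\|=O(1/N)$ and $\|\si_N'\|\leq C$, uniformly on $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.sphere}]
Take $Q_\si$ from Proposition~\ref{P.poly} and let $l$ be an even integer nearest to $N\sqrt{4+E}$. As $\sqrt{4+E}\geq2+\ka/5$, we have $l\geq2N+2d$ for large $N$. Substituting $Q_\si''/Q_\si=N^2\si_N^2+N\si_N'$ in~\eqref{VQ}, we obtain
\[
V[Q_\si]=\cV\Big(\frac{\la_l-\la_{2N}}{N^2},\si_N\Big)+\frac{4t(1-t)\si_N'+(4-2(n+1)t)\si_N}N\,.
\]
Here $(\la_l-\la_{2N})/N^2=E+O(1/N)$, and the last term is $O(1/N)$. The estimate follows by taking first $\ep'$ small and then $N$ large. Since $\cV(E,\cK)$ is a compact subset of $\cB$, this also ensures that $V[Q_\si]\in\cB$.
\end{proof}

\section{An exact inverse localization theorem on the torus}\label{S.torus}

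In this section $n\geq2$. The model to be reproduced is now the height of an eigenfunction along one of its crests. What matters in the statement is that the eigenvalue does not depend on the model.

\begin{theorem}\label{T.torus}
The flat metric of $\TT^n$ has an open $C^\infty$ neighborhood $\cN$ with the following property. Given $g\in\cN$, an integer $r\geq3$ and $\ep>0$, there are local coordinates $(s,y)\in\RR\times\RR^{n-1}$, a ball $B\subset\RR^{n-1}$ and arbitrarily large integers $k$ such that the following holds. For every smooth function $\phi$ with $\|\phi\|_{C^{r+2}(\RR^{n-1})}\leq1$, there is a $C^r$ metric $g'$ with $\|g'-g\|_{C^r}<\ep$ that has a smooth eigenfunction $u$ with eigenvalue $k^2$ satisfying:
\begin{enumerate}
\item $0$ is a regular value of $u$;
\item for $y\in B$, the function $u(\cdot,y)$ has a nondegenerate local maximum at a point $s_k(y)$ that depends smoothly on $y$, and $u(s_k(y),y)=e^{\phi(y)}$.
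\end{enumerate}
\end{theorem}

\begin{proof}
We begin by producing a foliation by closed geodesics. Fix a Diophantine vector $\om_0$. The KAM theorem~\cite{Sa} states that a smooth Hamiltonian that is close enough to $|\xi|^2/2$ in $C^\infty$, on a neighborhood of $\TT^n\times\{\om_0\}$, has a smooth invariant Lagrangian graph on which the flow is smoothly conjugate to the linear flow of $\om_0$. Let $\cN$ be a neighborhood of the flat metric on which this applies to the geodesic flow.

After pulling $g$ back by a diffeomorphism, there is then a closed 1-form $c+df$, with $c$ constant, such that $g^{-1}(c+df)=\om_0$. The energy is constant on the graph, so $\om_0\cdot\nabla f$ is constant. It therefore vanishes, and $f$ is constant. Normalizing, we get constant $c$ and $\om$ with
\begin{equation}\label{com}
g^{-1}c=\om\,,\qquad c\cdot\om=1\,.
\end{equation}
Take nearby rational vectors $c',\om'$ with $c'\cdot\om'=1$, and a matrix $L$ close to the identity that maps $\om$ to $\om'$ and $\ker c$ to $\ker c'$. Then $L^Tc'=c$, so the metric whose inverse is $Lg^{-1}(x)L^T$ satisfies~\eqref{com} with $c'$ and $\om'$. Thus we may assume that $c$ and $\om$ are rational.

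Next we construct the eigenfunction. Let $m\,dx$ be the volume form of $g$, let $\beta$ be a smooth function with $\om\cdot\nabla\beta=0$, and let $k$ be a positive integer with $kc\in\ZZ^n$. Set
\[
s:=c\cdot x\,,\qquad A:=m^{-1/2}e^\beta\,,\qquad \psi:=Ae^{iks}\,.
\]
By~\eqref{com}, the gradient of $s$ is the unit vector field $\om$, and $\Div_g(A^2\om)=0$. Hence $\De_g\psi=(\De_gA-k^2A)e^{iks}$. Fix an $(n-2)$-dimensional subspace of $\ker c$ and let $\Pi$ be the $g$-orthogonal projection onto it. Let $g'$ be obtained from $g$ by multiplying its restriction to the plane $\ker\Pi$ by a positive function $1+\nu$. Then
\[
(1+\nu)\De_{g'}v=\De_gv+\Div_g(\nu\,\Pi\nabla_g v)
\]
for every $v$. Since $\Pi\nabla_gs=0$, the equation $\De_{g'}\psi=-k^2\psi$ is equivalent to
\begin{equation}\label{transp}
k^2\eta+\Div_g(\eta Z)=-\De_gA\,,\qquad\text{where }\eta:=A\nu\,,\quad Z:=\Pi\nabla_g\log A\,.
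\end{equation}
Let $P_\tau$ be the solution operator of $\partial_\tau v+\Div_g(vZ)=0$. By Gr\"onwall's inequality its norm on $C^r$ is at most $Ce^{C\tau}$, uniformly for $\beta$ in a bounded subset of $C^{r+2}$. For large $k$, therefore,
\[
\eta:=-\int_0^\infty e^{-k^2\tau}P_\tau(\De_gA)\,d\tau
\]
solves~\eqref{transp}, and $\|\nu\|_{C^r}\leq C/k^2$ with the same uniformity. The function $u:=A\cos ks$ is an eigenfunction of $g'$ and satisfies the first item.

It remains to choose $\beta$. As $\om$ is rational, its orbit space is an $(n-1)$-torus. Let $y$ be linear coordinates on a small ball $2B$ of this torus, so that $(s,y)$ are local coordinates on $\TT^n$. For $|s|<\pi/(2k)$,
\[
\log u=\beta(y)-\tfrac12\log m(s,y)+\log\cos ks\,.
\]
For large $k$ the second derivative of this function in $s$ is negative. With $\gamma:=-\frac12\partial_s\log m$, its critical point $s_k(y)$ is the solution of $s=k^{-1}\arctan(\gamma(s,y)/k)$. It does not depend on $\beta$, and each of its derivatives is bounded uniformly in $k$. The critical value is $\beta+h_k$, where
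\[
h_k(y):=-\tfrac12\Big[\log m+\log\big(1+\gamma^2/k^2\big)\Big]_{s=s_k(y)}
\]
is also bounded in $C^\infty$. Take $\chi\in C^\infty_c(2B)$ equal to $1$ on $B$ and put $\beta:=\chi\,(\phi-h_k)$. These functions are bounded in $C^{r+2}$ independently of $k$ and $\phi$, so the theorem follows.
\end{proof}

\section{Proof of the main theorem}\label{S.main}

We return to the notation of Section~\ref{S.sphere}. Given a positive integer $K$, let us say that real functions $u,U,u_2,\dots,u_n\in C^2(\SS^n)$ form a \emph{$K$-configuration} if:
\begin{enumerate}
\item[(a)] for each $1\leq p\leq n-2$ there are $K$ cycles of dimension $p$ in $\{u<0\}$ and $K$ cycles of dimension $n-1-p$ in $\{u>0\}$ whose matrix of linking numbers is invertible;
\item[(b)] there are $K$ disjoint compact sets such that $U<1$ on their boundaries, each containing a nondegenerate local maximum of $U$ at which $U>1$;
\item[(c)] the map $(u,u_2,\dots,u_n)$ has at least $K$ nondegenerate zeros.
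\end{enumerate}
These conditions are structurally stable, that is, open in the $C^2$ topology. The proof needs two more ingredients. The first shows that exact inverse localization produces $K$-configurations for every $K$, with a fixed eigenvalue.

\begin{proposition}\label{P.unfold}
Fix even $N$ and $l$, a compact set $\cQ$ of admissible polynomials, and any $K$. There is a real polynomial $G$ such that, for all $Q\in\cQ$ and all small enough $\de>0$ (uniformly in $Q$), the span of $\cY_l$ and of the real and imaginary parts of
\[
\psi_\de:=(zw)^N(Q+\de G)(t)
\]
contains a $K$-configuration.
\end{proposition}

\begin{proof}
We work in the region $\frac14\leq t\leq\frac12$, $|y_i|\leq\rho:=1/(2\sqrt n)$, with the coordinates
\[
t\,,\qquad y\,,\qquad \vp:=\arg z\,,\qquad \vt:=\arg(zw)\,.
\]
There $f(t,y):=|zw|^N$ takes values in $(0,1]$, and the functions in $\cY_l$ do not depend on $\vt$. Observe that $Q>0$ on $[0,1]$. All the smallness conditions below are uniform in $Q$ by compactness.

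Let $s_i:=\frac14+\frac i{4n}$ for $0\leq i\leq n-2$. For each $1\leq p\leq n-2$ choose a compact interval $J_p\subset(s_{p-1},s_p)$ and $4K$ points in it, which we group into $K$ consecutive quadruples $t_1<t_2<t_3<t_4$. Let $G$ be a polynomial with exactly one simple zero between any two consecutive chosen points, no other complex zeros, and signs $-,+,-,+$ on each quadruple. After multiplying it by a small positive constant, we have
\begin{equation}\label{Gsmall}
|G(t)|<\rho^2|s_i-t|\qquad\text{for all $i$ and all }t\in J_1\cup\dots\cup J_{n-2}\,.
\end{equation}
Now define
\[
v_\de:=\Real\psi_\de-Y_Q+\de\,\cH\Big(\sum_{i=1}^{n-3}(s_i-x_1^2)\,y_i^2\Big)\,.
\]
This function is even in $\vp$, in $\vt$ and in each $y_i$. On $\{\vp=0\}$ it is given by
\begin{equation}\label{vde}
v_\de=f\,(Q+\de G)(\cos N\vt-1)+\de\Big(fG+\sum_i(s_i-t)\,y_i^2\Big)\,.
\end{equation}
In particular, $v_0$ vanishes together with its gradient on $\Sigma:=\{\vp=\vt=0\}$. The only second derivatives of $v_0$ that can be nonzero on $\Sigma$ are $\partial_\vp^2v_0$ and $\partial_\vt^2v_0=-N^2fQ<0$. But $v_0$ is an eigenfunction of $g_{V[Q]}$, so its Laplacian vanishes on $\Sigma$. It follows that $\partial_\vp^2v_0>0$ there. Hence there are $c,\vp_0>0$ such that, for small $\de$,
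\begin{equation}\label{convex}
v_\de\geq v_\de|_{\vp=0}+c\,\vp^2\qquad\text{when }\vt=0\,,\ |\vp|\leq\vp_0\,.
\end{equation}

Let us show that $u:=v_\de$ satisfies (a). With each quadruple in $J_p$ we associate the boxes
\begin{align*}
D^-&:=\big\{t_1\leq t\leq t_3,\ |\vt|\leq\tfrac\pi{2N},\ \vp=0,\ |y_i|\leq\rho\ (i<p),\ y_i=0\ (i\geq p)\big\}\,,\\
D^+&:=\big\{t_2\leq t\leq t_4,\ |\vp|\leq\vp_0,\ \vt=0,\ y_i=0\ (i<p),\ |y_i|\leq\rho\ (i\geq p)\big\}\,,
\end{align*}
of dimensions $p+1$ and $n-p$. On $J_p$ one has $s_i-t<0$ for $i<p$ and $s_i-t>0$ for $i\geq p$. Take $\de$ so small that $Q+\de G>0$ on $[0,1]$. Then~\eqref{vde} shows that $u<0$ on $\partial D^-$. On the faces $t=t_1,t_3$ this is because $G<0$, on the faces $|y_i|=\rho$ it follows from~\eqref{Gsmall}, and on the faces $|\vt|=\pi/(2N)$ we have $u\leq-fQ$. In the same way, \eqref{Gsmall}--\eqref{convex} show that $u>0$ on $\partial D^+$, provided that $\de|G|<c\vp_0^2$ on $J_p$.

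Boxes of opposite types can only meet on the $t$-axis. Thus $\partial D^+$ meets the box $D^-$ of the same quadruple transversally at the single point $t=t_2$, and it misses the boxes $D^-$ of the other quadruples. The linking matrix of the cycles $\partial D^-$ and $\partial D^+$ is therefore diagonal, with entries $\pm1$.

For (b), let $Y:=\cH((x_1^2+|w|^2)^{l/2})$, which equals $(1-|y|^2)^{l/2}$ on $\{\vp=0\}$. Write $\xi:=(\vp,\vt,y)$. On the axis $\{\xi=0\}$ we have $Y=1$, and the Hessian of $Y$ in $\xi$ is diagonal, with
\[
\partial_{y_i}^2Y=-l\,,\qquad \partial_\vt^2Y=0\,,\qquad \partial_\vp^2Y=-t\,l(l+2)\,.
\]
The last identity comes from $\De_0Y=-\la_lY$. As $\partial_\vt^2v_0<0$, we can fix $\ep>0$ such that the Hessian in $\xi$ of $Y+\ep v_0$ is negative definite on the axis. Set $U:=Y+\ep v_\de$. It is even in $\xi$, so there are $c',\rho'>0$ such that, for small $\de$,
\[
U(t,\xi)\leq U(t,0)-c'|\xi|^2\quad\text{if }|\xi|\leq\rho'\,,\qquad U(t,0)=1+\ep\de\,[t(1-t)]^{N/2}G(t)\,.
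\]
Hence, for small $\de$, $U<1$ on the boundary of $\{t_1\leq t\leq t_3,\ |\xi|\leq\rho'\}$. The polynomial $U(t,0)-1$ has only real zeros, so its logarithm has negative second derivative between the two zeros adjacent to $t_2$. It thus has a nondegenerate positive maximum there. By evenness, this is a nondegenerate local maximum of $U$.

For (c), take as $u_2,\dots,u_n$ the functions
\[
\Imag\psi_\de=f\,(Q+\de G)\sin N\vt\,,\qquad \Imag z^l\,,\qquad y_i\Real z^{l-1}\quad(1\leq i\leq n-3)\,,
\]
of which all but the first belong to $\cY_l$. They vanish on the axis, where their differentials are nonzero multiples of $d\vt$, $d\vp$ and $dy_i$. Since $u=\de fG$ on the axis, each zero of $G$ gives a nondegenerate common zero.
\end{proof}

The functions in this proposition are eigenfunctions only as long as two eigenvalues coincide, and later perturbations must respect this. The second ingredient describes how the eigenvalues move. Let $H_N$ be the closure in $L^2(\SS^n)$ of the functions $(zw)^NQ(t)$, with $Q$ a polynomial.

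\begin{proposition}\label{P.simple}
For $V\in\cB$ and $N\geq1$, the eigenvalues of $-\De_V$ on $H_N$ are simple. Near any given $V$, each of them is a $C^1$ function $\mu(V)$, with an eigenfunction $\psi(V)\in C^2(\SS^n)$ that depends continuously on $V$. Furthermore,
\[
d\mu_V(W)=\int_0^1W(t)\,\varrho(t)\,dt\,,
\]
where $\varrho$ is integrable and $t^{-N}\varrho(t)$ has a finite positive limit as $t\to0$.
\end{proposition}

\begin{proof}
As $L_N$ does not raise degrees, $H_N$ is spanned by spherical harmonics. It is also invariant under multiplication by $V(t)$. On this space $-\De_V=-\De_0+N^2V$ is therefore self-adjoint with compact resolvent. An eigenfunction $(zw)^NQ(t)$ is smooth, so $Q$ solves~\eqref{ODE} on $(0,1)$ and $t^{N/2}Q$ is bounded near $0$. The point $t=0$ is a regular singular point of~\eqref{ODE}, with exponents $0$ and $-N$. Hence $Q$ is a multiple of the holomorphic solution with $Q(0)=1$, and the eigenvalue is simple.

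The perturbation theory of simple eigenvalues~\cite{Kato} and elliptic regularity now give the dependence on $V$, together with the formula
\[
d\mu_V(W)=N^2\int_{\SS^n}W|\psi|^2\Big/\int_{\SS^n}|\psi|^2\,.
\]
Integrating over the level sets of $t$, we see that $\varrho$ is a positive multiple of $t^N(1-t)^{N+(n-3)/2}|Q|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Fix $\ka$ so small that all the metrics $g_V$ with $V\in\cB$ lie in the given neighborhood. Let $\cU_0:=\cB$ and $V_0:=\ka$. We will construct, for $j\geq1$, even integers $N_1<N_2<\cdots$ and $l_j\geq2N_j$, and open balls $\cU_j$ with centers $V_j$, radii at most $2^{-j}$ and $\overline{\cU_j}\subset\cU_{j-1}$. On $\cU_j$ there will be an eigenvalue $\mu_j(V)$ and an eigenfunction $\psi_j(V)\in H_{N_j}$ as in Proposition~\ref{P.simple}, with the following properties:
\begin{enumerate}
\item[(A)] $\mu_i(V_j)=\la_{l_i}$ for all $1\leq i\leq j$;
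\item[(B)] for all $V\in\cU_j$, the span of $\cY_{l_j}$, $\Real\psi_j(V)$ and $\Imag\psi_j(V)$ contains a $K_j$-configuration, where $K_j:=\lceil F(\la_{l_j})\rceil$.
\end{enumerate}

Assume that $j\geq0$ steps have been completed, and consider the map
\[
\Phi:\cU_j\to\RR^j\,,\qquad \Phi(V):=\big(\mu_i(V)-\la_{l_i}\big)_{i=1}^j\,.
\]
(When $j=0$ the parameter space below is a point.) By Proposition~\ref{P.inv}, $V_j=\cV(E,\si)$ with $|E-\ka|\leq\ka/10$ and $\|\si\|\leq\ka/100$. The derivative of $\Phi\circ\cV(E,\cdot)$ at $\si$ is
\[
\beta\mapsto\Big(\int_0^1\big[4(1-2t)+8t(1-t)\si\big]\,\beta\,\varrho_i\,dt\Big)_{i=1}^j\,.
\]
The bracket does not vanish at $t=0$, and the densities $\varrho_i$ vanish there to the distinct orders $N_i$. These $j$ functionals are thus linearly independent on polynomials. Hence there are real polynomials $\beta_1,\dots,\beta_j$ such that $\si_\tau:=\si+\sum_i\tau_i\beta_i$ satisfies $\Phi(\cV(E,\si_\tau))=\tau+o(|\tau|)$. Choose $\tau_0>0$ such that
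\[
\|\si_\tau\|\leq\ka/80\,,\qquad \cV(E,\si_\tau)\in\cU_j\,,\qquad \big|\Phi(\cV(E,\si_\tau))-\tau\big|\leq\tau_0/2
\]
whenever $|\tau|\leq\tau_0$. By compactness there is $\ep>0$ such that, for these $\tau$,
\begin{equation}\label{close}
\|V-\cV(E,\si_\tau)\|<2\ep\quad\Longrightarrow\quad V\in\cU_j\ \text{ and }\ |\Phi(V)-\tau|\leq\tau_0\,.
\end{equation}

Apply Theorem~\ref{T.sphere} to $\cK:=\{\si_\tau:|\tau|\leq\tau_0\}$. We get $N_{j+1}$ (larger than the previous $N_i$), $l_{j+1}$ and admissible polynomials $Q_\tau$. The number $K_{j+1}$ is now determined, and Proposition~\ref{P.unfold} provides a polynomial $G$. Fix $\de>0$ so small that the conclusion of that proposition holds, that no $Q_\tau+\de G$ vanishes in $D$, and that
\[
W_\tau:=V[Q_\tau+\de G]
\]
is within distance $\ep$ of $V[Q_\tau]$ for all $\tau$. By~\eqref{close}, the continuous map $\tau\mapsto\tau-\Phi(W_\tau)$ sends the ball $|\tau|\leq\tau_0$ to itself. Brouwer's theorem gives a point $\tau_*$ with $\Phi(W_{\tau_*})=0$.

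Set $V_{j+1}:=W_{\tau_*}$. By~\eqref{VQ}, the function $(zw)^{N_{j+1}}(Q_{\tau_*}+\de G)$ is an eigenfunction of $g_{V_{j+1}}$ with eigenvalue $\la_{l_{j+1}}$. Let $\psi_{j+1}$ and $\mu_{j+1}$ be their continuations. Then (A) holds, and (B) holds on a small enough ball $\cU_{j+1}$ by structural stability. This completes the induction.

The sequence $V_j$ converges in $\cA$ to a function $V$ that lies in every $\cU_j$. The metric $g_V$ is analytic, and $\mu_j(V)=\la_{l_j}$ for all $j$ by (A) and continuity. By (B), the eigenspace of $\la_{l_j}$ contains a $K_j$-configuration. Conditions (b) and (c) give the second and third items of the theorem.

To prove the first item, notice that the functions of $\cY_{l_j}$ have no common zero. Indeed, $\cH1=1$ on $\{x_2=0\}$, and the rotations generated by $X$ preserve $\cY_{l_j}$ and carry this set through every point. By the parametric Sard theorem, we can add to $u$ a small element of $\cY_{l_j}$ so that $0$ becomes a regular value and (a) still holds. A cycle that bounds in $\{u\leq0\}$ has zero linking number with every cycle in $\{u>0\}$, so (a) implies that $b_p(\{u\leq0\})\geq K_j$. Finally, as $H_p(\SS^n)=0$, the Mayer--Vietoris sequence shows that
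\[
H_p\big(u^{-1}(0)\big)\longrightarrow H_p(\{u\leq0\})\oplus H_p(\{u\geq0\})
\]
is onto. Hence $b_p(u^{-1}(0))\geq K_j\geq F(\la_{l_j})$.
\end{proof}

\section{Proof of the theorem on generic metrics}\label{S.generic}

The eigenvalue in Theorem~\ref{T.torus} is multiple. To obtain an open set of metrics, we must split it without losing the eigenfunction.

\begin{proposition}\label{P.split}
Let $g$ be a $C^r$ metric on $\TT^n$, $r\geq3$, and let $u$ be an eigenfunction with eigenvalue $\la>0$ and with $0$ as a regular value. There are metrics converging to $g$ in $C^r$ that have simple eigenvalues converging to $\la$, with eigenfunctions converging to $u$ in $C^2$.
\end{proposition}

\begin{proof}
Let $\cE$ be the eigenspace and $\cE'$ the orthogonal complement of $u$ in $\cE$, which we can assume to be nontrivial. For a smooth function $h$, consider the metrics $e^{2\ep h}g$. By Rellich's theorem~\cite{Kato}, the eigenvalue splits into analytic branches with analytic eigenfunctions. At $\ep=0$ these eigenfunctions are an orthonormal basis of $\cE$ that diagonalizes the form
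\[
q_h(v,v'):=\int h\,\big[(n-2)\nabla v\cdot\nabla v'-n\la vv'\big]=\int h\,T(vv')\,,\qquad T:=\tfrac{n-2}2\De-2\la\,,
\]
and the diagonal entries are the derivatives of the branches. It is therefore enough to find $h$ such that $q_h(u,\cdot)=0$ on $\cE$ and $q_h$ is positive definite on $\cE'$.

Suppose that there is no such $h$. We then separate the subspace $\{q_h|_{\cE'}:q_h(u,\cdot)=0\}$ from the open cone of positive definite forms. This gives nonzero functions $v_1,\dots,v_m\in\cE'$, with $m\geq1$, such that $\sum_iq_h(v_i,v_i)=0$ whenever $q_h(u,\cdot)=0$. By linear algebra, there is $v\in\cE$ with $\sum_iq_h(v_i,v_i)=q_h(u,v)$ for all $h$. Since $T$ is injective,
\[
v_1^2+\dots+v_m^2=uv\,.
\]
Thus $v_1$ vanishes on the boundary of each nodal domain of $u$. On such a domain $u$ is a first Dirichlet eigenfunction, so $v_1$ is a multiple of $u$ there. By unique continuation the same is true on all of $\TT^n$, which contradicts $0\neq v_1\in\cE'$.
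\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.generic}]
Let $\cN$ be as in Theorem~\ref{T.torus}. For a positive integer $j$, say that a metric has property $(P_j)$ if it has a simple eigenvalue $\la>j$ with an eigenfunction that has more than $F(\la)$ nondegenerate local maxima. A simple eigenvalue and its eigenfunction, the latter in the $C^2$ norm, depend continuously on the metric in the $C^3$ topology. Hence $(P_j)$ is open among $C^3$ metrics.

To prove that it is dense in $\cN$, fix $g\in\cN$, $r\geq3$ and $\ep>0$, and take $k$ as in Theorem~\ref{T.torus} with $k^2>j$. Let
\[
\phi(y):=\de\sum_{i=1}^{n-1}\cos Ky_i\,.
\]
We choose $K$ so large that $\phi$ has more than $F(k^2)$ maxima in $B$, and then $\de>0$ so small that $\|\phi\|_{C^{r+2}}\leq1$. Each of these maxima gives a nondegenerate local maximum $(s_k(y),y)$ of the eigenfunction $u$ of $g'$. By Proposition~\ref{P.split}, there are $C^r$ metrics arbitrarily close to $g'$ with property $(P_j)$, and by openness there are smooth ones. Since $r$ and $\ep$ are arbitrary, $(P_j)$ defines an open and dense subset of $\cN$. The intersection of these sets over $j$ is the required residual set.
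\end{proof}

\section{Final remark: the remaining cases}\label{S.final}

Theorem~\ref{T.main} settles the question of the Betti numbers of regular nodal sets of analytic metrics in every dimension and every degree that Courant's theorem does not control. It does not cover critical points or common zeros on analytic surfaces. There the construction of Section~\ref{S.sphere} is not available, because the spherical harmonics on $\SS^2$ of a given degree that are invariant under a circle of rotations form a one-dimensional space. Likewise, Theorem~\ref{T.generic} concerns critical points only, and we do not know whether the Betti numbers of nodal sets can grow arbitrarily fast for a locally generic set of metrics.

\end{document}
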